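\documentclass[a4paper]{amsart}
\usepackage[all]{xy}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\diag}{diag}
\def\PP{\mathbb P}
\def\cA{\mathcal A}
\def\cC{\mathcal C}
\def\cL{\mathcal L}
\def\cO{\mathcal O}
\def\cT{\mathcal T}

\begin{document}

\title[A duality of cubic surfaces]{On a duality of cubic surfaces and the Hasse principle for their universal torsors}
\author{Claude}
\date{Autonomous unpublished manuscript}

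\begin{abstract}
Orthogonal sections of the self-dual cubic sixfold $\det M=l^2m$ by $3$-spaces are cubic surfaces. We show that they carry birational conic bundles and, when both are smooth, have the same Galois action on their $27$ lines. Every smooth cubic surface with a rational point is such a section. If it has a Galois-stable double-six, its dual can be made singular. Over a number field this yields the Hasse principle, together with weak approximation, for the universal torsors that split the quaternion algebra of the double-six.
\end{abstract}

\maketitle

Let $k$ be a field of characteristic zero and $X\subset\PP^3_k$ a smooth cubic surface. Write $\overline X=X\times_k\bar k$, and let $T$ be the torus with character lattice $\Pic\overline X$. A $T$-torsor $\cT\to X$ is {\it universal} if its type is the identity of $\Pic\overline X$. Colliot-Th\'el\`ene and Sansuc \cite{CTS} asked whether, over a number field, universal torsors satisfy the Hasse principle and weak approximation. A positive answer for $X$ gives the following property.

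\begin{definition}
A smooth, geometrically rationally connected variety over a number field has {\it property} (BM) if the rational points of a smooth projective model are dense in its Brauer--Manin set. This property is a stable birational invariant.
\end{definition}

Suppose that one of the $36$ double-sixes of $X$ is Galois-stable, and let $K=k(\sqrt d)$ be the field of definition of its two halves. Over $K$ the surface is a blow-up of a Severi--Brauer surface, and a cubic surface with a quadratic point has a rational point. Hence over a number field $X$ satisfies the Hasse principle, and we may assume that $X(k)\ne\emptyset$.

If $K\neq k$, then $X=\{\det N=0\}$ for a hermitian $3\times3$ matrix $N$ of linear forms over $K$ (Lemma \ref{herm}). At a point $P\in X$ the form $N(P)$ has rank $2$. Let $\Delta(P)$ be the determinant of its nondegenerate part. The quaternion algebras
$$\cA(P)=(d,-\Delta(P))$$
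define a class $\cA\in\Br X$, which is Swinnerton-Dyer's class of the double-six \cite{SD}. If $K=k$ we put $\cA=0$. The pull-back of $\cA$ to a universal torsor comes from $\Br k$, by \cite[Th.~2.1.2]{CTS}.

Our main arithmetic result is the following.

\begin{theorem}\label{main}
Let $X$ be a smooth cubic surface over a number field $k$, with a rational point and a Galois-stable double-six. Let $\cT$ be a universal torsor over $X$. Assume that $\cA$ vanishes on $\cT$ or, more generally, that it becomes equal on $\cT$ to $\cA(P)$ for some $P\in X(k)$. Then $\cT$ satisfies the Hasse principle and weak approximation.
\end{theorem}

The point $P$ is not required to lift to $\cT$. In terms of the surface we obtain:

\begin{corollary}\label{closure}
Let $X$ be as in Theorem \ref{main}.
\begin{itemize}
\item[(i)] A point $(P_\nu)$ of the Brauer--Manin set lies in the closure of $X(k)$ if and only if some $P\in X(k)$ satisfies $\cA(P)=\cA(P_\nu)$ at all places $\nu$. This is always the case if all $\cA(P_\nu)$ vanish.
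\item[(ii)] If $\cA$ takes a nonzero value on $X(k_\nu)$ for at most one place $\nu$, then all universal torsors over $X$ satisfy the Hasse principle and weak approximation, and $X$ has property {\rm(BM)}.
\end{itemize}
\end{corollary}

The proof rests on a construction that applies to arbitrary cubic surfaces. Let $E$ be the $8$-dimensional space of triples $x=(M,l,m)$, where $M$ is a symmetric $3\times3$ matrix and $l,m$ are scalars. Put
$$F(x)=\det M-l^2m,\qquad \langle x,x'\rangle=\Tr(MM')-2ll'-mm',$$
and let $\Sigma=\{F=0\}\subset\PP^7$. To a $4$-dimensional subspace $V\subset E$ we attach
$$X=\Sigma\cap\PP(V),\qquad X'=\Sigma\cap\PP(V^\perp).$$
Let $\cC$ and $\cC'$ be the smooth conic bundles $v^tMv=0$ over the open subsets $lm\neq0$ of $X$ and $X'$. We call $V$ {\it admissible} if $X$ is a smooth surface and $e=(0,1,0)\notin V$.

\begin{theorem}\label{duality}
Let $k$ be any field of characteristic zero.
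\begin{itemize}
\item[(i)] If $V$ is admissible, then $X'$ is a normal, geometrically rational cubic surface, and $\cC$ and $\cC'$ are birational over $k$.
\item[(ii)] If $X$ and $X'$ are both smooth, there is a Galois-equivariant bijection between their lines that preserves incidence. In particular $\Pic\overline X\cong\Pic\overline{X'}$. Moreover $X(k)\ne\emptyset$ if and only if $X'(k)\neq\emptyset$.
\item[(iii)] Every smooth cubic surface with a rational point comes from an admissible subspace $V$.
\end{itemize}
\end{theorem}

\begin{remark}
Universal torsors over del Pezzo surfaces were embedded in cones over flag varieties by Serganova and Skorobogatov \cite{SS} and by Zhgoon \cite{Z}, following a conjecture of Batyrev. Their arithmetic is well understood for cubic surfaces containing a rational line. There property (BM) is due to Salberger and Skorobogatov \cite{SalSk}, and the rationality of torsors with a point to Tschinkel and Zhang \cite{TZ}. In degrees $1$ and $2$ such torsors need not be stably rational \cite{STZ}.

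The stabilizer of a double-six is a different maximal subgroup of $W(E_6)$, of order $1440$ (see \cite{EJ} for examples). A surface with this Galois group has Picard rank one, so it has no conic bundle. To our knowledge Theorem \ref{main} is the first Hasse principle for universal torsors over such surfaces.

We do not prove the full conjecture of Colliot-Th\'el\`ene and Sansuc for cubic surfaces. For surfaces with a double-six, Theorem \ref{main} reduces it to finding a rational point with a prescribed nonzero value of $\cA$, and that question remains open.
\end{remark}

\begin{remark}
Self-dual hypersurfaces built as differences of determinants go back to Perazzo, and have been generalized by Russo (see \cite{Cat}). Orthogonal linear sections were used by Hassett and Tschinkel \cite{HT} to relate determinantal cubic surfaces to six-nodal cubic threefolds, and by Iliev and Manivel \cite{IM} for cubic sevenfolds. The construction of \cite{HT} is the closest precedent for Section \ref{sec:six}.
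\end{remark}

Here is an outline of the proof. The cubic $\Sigma$ contains a family of $3$-spaces $\PP(\Lambda)$, parametrized by an open subset of a quadric fourfold and closed under $\Lambda\mapsto\Lambda^\perp$. The members through a general point of $\Sigma$ form the conic $v^tMv=0$. Now $\Lambda$ meets $V$ exactly when $\Lambda^\perp$ meets $V^\perp$. So a single threefold $\Phi$ is birational to both conic bundles.

Given a stable double-six and a rational point, we choose $V$ so that $\cC$ has class $\cA$ and $X'$ has a rational singular point. Projection from this point turns $\cC$ into a conic bundle over $\PP^2$ with discriminant of degree at most $5$. Over the lines of $\PP^2$ Salberger's theorem on zero-cycles applies, and the fibration method gives (BM) for every torsor under a torus over a model of $\cC$. If $\cT$ splits $\cA$, then one of these torsors is birational to $\cT\times\PP^1$.
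$$
\xymatrix{
\cT\times_X\cC\ar[r]\ar[d] & \cC\ar[d]\ar[r]^{\rm bir} & \Phi & \cC'\ar[l]_{\rm bir}\ar[d] & \\
\cT\ar[r] & X & & X'\ar@{-->}[r]^{\rm bir} & \PP^2
}
$$

\vspace{1ex}

{\bf Further notation.} We write $v\cdot\varphi$ and $v\times\varphi$ for the standard scalar and vector products on $k^3$. The adjugate of a matrix $M$ is $\adj M$, and the conjugate transpose of a matrix $N$ over $K$ is $N^*$. The Chow group of zero-cycles of degree zero on $S$ is $A_0(S)$. We use freely that a smooth cubic surface with a rational point has a Zariski dense set of them \cite{Kol}.

\section{The linear spaces on the cubic sixfold $\Sigma$}

For $x=(M,l,m)$ put $x^\#=(\adj M,\,lm,\,l^2)$. The differential of $F$ at $x$ is $\langle x^\#,\cdot\rangle$. Hence
\begin{equation}\label{sing}
\Sing\Sigma=\{l=0,\ \rk M\leqslant1\},
\end{equation}
which has dimension $3$. Since $\det\adj M=(\det M)^2$ and $\adj\adj M=(\det M)M$, we have
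\begin{equation}\label{sharp}
F(x^\#)=0\quad\text{and}\quad(x^\#)^\#=l^2m\cdot x\qquad\text{whenever }F(x)=0.
\end{equation}
Thus $\Sigma$ is self-dual.

Consider the fourfold
$$\cL=\{(v:\varphi)\in\PP(k^3\oplus k^3)\ :\ v\cdot\varphi=0,\ v\ne0,\ \varphi\neq0\}.$$
Let $(v:\varphi)\in\cL$. If $\tau\cdot\varphi=0$, then $v\times\tau=c(\tau)\varphi$ for a scalar $c(\tau)$. Define
$$\Lambda(v:\varphi)=\{(M,l,m)\ :\ Mv=l\varphi,\quad \tau^tM\tau=-m\,c(\tau)^2\ \text{ for all }\tau\perp\varphi\}.$$

\begin{lemma}\label{lambda}
The space $\Lambda(v:\varphi)$ has dimension $4$, the form $F$ vanishes on it, and $\Lambda(v:\varphi)^\perp=\Lambda(\varphi:v)$.
\end{lemma}

\begin{proof}
Let $g\in SL_3$ act by $v\mapsto gv$, $\varphi\mapsto g^{-t}\varphi$, $M\mapsto g^{-t}Mg^{-1}$, and on the second argument of the pairing by $M'\mapsto gM'g^t$. The assertions are invariant under this action, so we may take $v=e_1$ and $\varphi=e_3$. Then
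\begin{align*}
\Lambda(e_1:e_3)&=\{M_{11}=M_{12}=0,\ M_{13}=l,\ M_{22}=-m\},\\
\Lambda(e_3:e_1)&=\{M_{33}=M_{23}=0,\ M_{13}=l,\ M_{22}=-m\}.
\end{align*}
On the first space $\det M=-M_{13}^2M_{22}=l^2m$. For $x$ in the first space and $x'$ in the second, $\Tr(MM')=2ll'+mm'$.
\end{proof}

\begin{lemma}\label{fibres}
Let $x=(M,l,m)$ be a smooth point of $\Sigma$, and let $\cL_x=\{\lambda\in\cL: x\in\Lambda(\lambda)\}$. Then $\dim\cL_x\leqslant1$. If $lm\neq0$, then $\cL_x$ consists of the points $(v:Mv/l)$ with $v^tMv=0$.
\end{lemma}

\begin{proof}
Let $l\neq0$ and $(v:\varphi)\in\cL_x$. Then $\varphi=Mv/l$. Hence $M\ne0$, and $v$ lies on the conic $v^tMv=0$. Conversely, let $lm\neq0$, so that $M$ is invertible, and let $v$ lie on this conic. We may assume that $v=e_1$ and $Mv/l=e_3$. Then $l^2m=\det M=-l^2M_{22}$, so $x\in\Lambda(e_1:e_3)$.

Let $l=0$. Then $M$ has rank $2$ by \eqref{sing}, and $v$ must span its kernel. Fix such a $v$ and write $\varphi=v\times\tau$ with $\tau\in k^3/kv$. The remaining condition $\tau^tM\tau=-m$ defines a curve.
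\end{proof}

\begin{lemma}\label{meet}
If $\Lambda_1=\Lambda(v_1:\varphi_1)$ and $\Lambda_2=\Lambda(v_2:\varphi_2)$ contain a common smooth point $x$ of $\Sigma$, then $\dim\Lambda_1\cap\Lambda_2\geqslant2$.
\end{lemma}

\begin{proof}
If $v_1$ and $v_2$ are proportional, each $\Lambda_i$ imposes one condition on the $4$-dimensional space $\{l=0,\ Mv_1=0\}$, and we are done.

Otherwise the coordinate $l$ of $x$ is nonzero, since $Mv_1=Mv_2=0$ would force $\rk M\leqslant1$. The symmetry of $M$ then gives $v_1\cdot\varphi_2=v_2\cdot\varphi_1$. Call this number $s$, and put $n=v_1\times v_2$. For $\tau\perp\varphi_1$ we have
$$n\cdot\tau=-v_2\cdot(v_1\times\tau)=-s\,c(\tau).$$
So $(nn^t,0,-s^2)$ lies in $\Lambda_1$, and likewise in $\Lambda_2$. This vector is not proportional to $x$.
\end{proof}

\section{The dual surface and the two conic bundles}\label{sec:dual}

A hypersurface $\det M=0$ in $\PP^3$ with $M$ symmetric is always singular, because the condition $\rk M\leqslant1$ has codimension at most $3$. So if $X$ is smooth, neither $l$ nor $m$ vanishes identically on $V$. If $V$ is admissible, the same holds on $V^\perp$. Indeed, $V$ contains neither $e$ nor the singular point $(0,0,1)$ of $\Sigma$. It also follows that $V$ and $V^\perp$ are both admissible when $X$ and $X'$ are both smooth.

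\begin{proposition}\label{normal}
Let $X$ be smooth. Then $X'$ is a cubic surface, and its singular locus is the finite set $\PP(V^\perp)\cap\Sing\Sigma$.
\end{proposition}

\begin{proof}
We work over $\bar k$. Suppose that the differential of $F|_{V^\perp}$ vanishes at $x'\neq0$. Then $F(x')=0$, and $x=(x')^\#$ belongs to $V$. By \eqref{sharp}, $F(x)=0$ and $x^\#\in\bar kx'\subset V^\perp$. If $x\neq0$, it is a singular point of $X$. Hence $x=0$ and $x'\in\Sing\Sigma$.

By \eqref{sing} we can write $x'=(aa^t,0,m')$, and $x'\in V^\perp$ means that
$$a^tMa=m'm\qquad\text{on }V.$$
Since $m\ne0$ on $V$, the vector $a$ is nonzero and determines $m'$. Suppose that infinitely many points $[a]\in\PP^2$ occur. Then the conics $M$ parametrized by the plane $m=0$ of $\PP(V)$ have a common component. So they are all singular or all proportional. In the first case $X$ contains this plane, and in the second it cuts the plane in a triple line. Both are impossible for a smooth cubic surface.
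\end{proof}

\begin{proof}[Proof of Theorem \ref{duality} (i)]
By Proposition \ref{normal} the surface $X'$ is normal and geometrically integral. Put
$$\Phi=\{\lambda\in\cL: V\cap\Lambda(\lambda)\neq0\}.$$
As $\dim V=\dim\Lambda=4$ and $\dim E=8$, we have
\begin{equation}\label{dims}
\dim V\cap\Lambda=\dim V^\perp\cap\Lambda^\perp.
\end{equation}
Lemmas \ref{lambda} and \ref{fibres} therefore give morphisms
$$\cC\to\Phi,\quad(x,v)\mapsto(v:Mv/l),\qquad\qquad \cC'\to\Phi,\quad(x',u)\mapsto(M'u/l':u).$$
We check over $\bar k$ that both are birational.

{\bf Step 1.} {\it $\Phi$ is irreducible of dimension $3$.} Locally $\Phi$ is the zero set of a determinant in the fourfold $\cL$, so its components have dimension at least $3$. On the other hand $\Phi=\bigcup_{x\in X}\cL_x$. By Lemma \ref{fibres}, the points $x$ with $lm\ne0$ contribute the image of the irreducible threefold $\cC$. The other points contribute a set of dimension at most $2$.

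{\bf Step 2.} {\it Both morphisms are birational.} Let $B\subset\Phi$ be the locus where the dimension \eqref{dims} exceeds $1$. For $\lambda\in B$ the linear space $\PP(V\cap\Lambda(\lambda))$ lies on $X$, so it is one of the $27$ lines. By Lemma \ref{fibres}, $\dim B\leqslant1$. The fibres of $\cC\to\Phi$ and $\cC'\to\Phi$ over $\lambda$ embed in $\PP(V\cap\Lambda)$ and $\PP(V^\perp\cap\Lambda^\perp)$ respectively. Hence the preimages of $B$ have dimension at most $2$, and both morphisms are injective outside these preimages. By Step 1 they are birational.

Finally, $\cC$ is geometrically rationally connected and dominates $X'$. So $X'$ is geometrically rational.
\end{proof}

\begin{proof}[Proof of Theorem \ref{duality} (ii)]
Let $G\subset\mathrm{Gr}(4,E)$ be the open set where $X$ and $X'$ are smooth. By \eqref{sing} and Bertini's theorem it is nonempty, and at its generic point the sections of $X$ and $X'$ by the planes $l=0$ and $m=0$ are smooth. The lines on $X$ and on $X'$ form finite \'etale covers of the smooth variety $G$, and incidence is locally constant. It is therefore enough to construct the bijection at the generic point. In particular we may assume that no line of $X$ or $X'$ lies in a plane $l=0$ or $m=0$.

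Let $\ell\subset\overline X$ be a line. Choose vectors $x_0=(M_0,0,m_0)$ and $x_1=(M_1,1,m_1)$ spanning it. The matrix $M_0$ has rank $2$; let $v$ span its kernel. The coefficient of $t$ in $F(x_0+tx_1)=0$ is $\Tr(\adj M_0\cdot M_1)$, so $v^tM_1v=0$. Put $\varphi=M_1v$. Then $Mv=l\varphi$ along $\ell$. Also $\varphi\neq0$, because $\det M=l^2m$ does not vanish identically on $\ell$. By Lemma \ref{fibres}, $\ell\subset\PP(\Lambda)$ for $\Lambda=\Lambda(v:\varphi)$. The equation $Mv=l\varphi$ shows that $(v:\varphi)$ is the only point of $\cL$ with this property.

By \eqref{dims}, $\ell'=\PP(V^\perp\cap\Lambda^\perp)$ is a line on $\overline{X'}$. The map $\ell\mapsto\ell'$ is Galois-equivariant, and the same construction for $X'$ gives its inverse.

Let $\ell_1$ and $\ell_2$ be distinct lines that meet. By Lemma \ref{meet}, $\dim(\Lambda_1+\Lambda_2)\leqslant6$. This sum meets $V$ in dimension at least $3$, so $\dim(V+\Lambda_1+\Lambda_2)\leqslant7$. Taking orthogonal complements, we see that $\ell_1'$ meets $\ell_2'$. The converse follows by symmetry.

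Now let $V\in G(k)$ be arbitrary and $X(k)\ne\emptyset$. There is a rational point with $lm\neq0$, so $\cC$ has a point over an extension of degree at most $2$. By part (i) and the Lang--Nishimura lemma so does $X'$. Hence $X'(k)\neq\emptyset$. The converse again follows by symmetry.
\end{proof}

Part (iii) is not needed for Theorem \ref{main} and is proved in the Appendix.

\section{The dual of a surface with a Galois-stable double-six}\label{sec:six}

In this section $X$ has a rational point and a Galois-stable double-six, and $K=k(\sqrt d)\neq k$. We begin with a standard fact (cf.\ \cite{B}).

\begin{lemma}\label{herm}
There is a hermitian $3\times3$ matrix $N$ of linear forms over $K$ such that $X=\{\det N=0\}$. It has rank $2$ at every point of $X$.
\end{lemma}

\begin{proof}
Contracting one half of the double-six maps $X_K$ to $\PP^2_K$. Let $L$ be the pull-back of $\cO(1)$. Its conjugate is $\overline L=L^{-1}(2)$. On $\PP^3_K$ there is a minimal resolution
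$$0\to\cO(-1)^3\xrightarrow{\ N\ }\cO^3\to L\to0,$$
and $\det N$ is an equation of $X$ \cite[\S6]{B}. The cokernel of $N^t$ is $\mathcal Ext^1(L,\cO(-1))=\overline L$. So $N^*$ also has cokernel $L$. By the uniqueness of minimal resolutions, $N^*B=AN$ for a pair $A,B\in GL_3(K)$, which is unique up to a common scalar.

Applying $*$ gives $B^*=\rho A$ and $A^*=\rho B$ with $\rho\bar\rho=1$. By Hilbert's Theorem 90 we can rescale the pair so that $\rho=1$. Then $AN=N^*A^*$ is hermitian.
\end{proof}

The class $\cA$ is represented by $(d,-\xi^*\adj(N)\xi/h^2)$, where $\xi\in K^3$ and $h$ is a linear form. The functions $\xi^*\adj(N)\xi$ differ by norms and have no common zero on $X$. Hence $\cA\in\Br X$.

For $P\in X(k)$ let $t_P$ be the birational involution of $X$ that sends a point to the third intersection point of its chord through $P$.

\begin{lemma}\label{chord}
We have $t_P^*\cA=\cA+\cA(P)$ in $\Br k(X)$. The rational points at which $\cA$ vanishes are Zariski dense in $X$.
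\end{lemma}

\begin{proof}
Let a line meet $X$ in exactly three distinct points, all defined over an extension of $k$ that does not contain $K$. Represent them by vectors with $x_1+x_2+x_3=0$, and let $u_i$ span the kernel of $N(x_i)$. The $u_i$ are eigenvectors of a nondegenerate pencil for distinct eigenvalues, so they form a basis. For $i\neq j$ the linear form $u_i^*N(x)u_j$ vanishes at $x_i$ and at $x_j$, hence on the whole line. In this basis the three matrices are therefore
$$\diag(0,b,-c),\qquad\diag(-a,0,c),\qquad\diag(a,-b,0).$$
The values of $\cA$ are $(d,bc)$, $(d,ac)$ and $(d,ab)$, and their sum is zero. Applied to the generic chord through $P$, this gives the first assertion.

Suppose that $P$ lies on no line of $\overline X$. The tangent plane section at $P$ is then a $k$-rational curve. At every point $Q\neq P$ of this curve, $t_P$ is regular and takes the value $P$. So $\cA(P)=\cA(Q)+\cA(P)$, that is, $\cA(Q)=0$. These curves are dense as $P$ varies.
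\end{proof}

\begin{proposition}\label{node}
The surface $X$ comes from an admissible $V\subset E$ such that the generic fibre of $\cC\to X$ has class $\cA$ and $X'$ is singular at the rational point $s=(e_1e_1^t,\,0,\,-1/d)$.
\end{proposition}

\begin{proof}
{\bf Step 1.} {\it A normal form for $N$.} Choose $O\in X(k)$ on no line of $\overline X$, and let $u\in K^3$ span the kernel of $N(O)$. The kernel of the map
$$K^4\to K^3,\qquad x\mapsto N(x)u,$$
is a linear space on $X$ through $O$, so it is the point $O$ itself. Thus the map is surjective, and the image of $k^4$ is a $k$-structure on $K^3$. The dual $k$-structure is
$$U=\{w\in K^3: w^*N(x)u\in k\ \text{ for all }x\in k^4\}.$$
It contains $u$, since $N$ is hermitian.

Take a basis $e_1=u,\,e_2,\,e_3$ of $U$. In this basis the first row, the first column and the diagonal of $N$ are defined over $k$. Hence
$$N=M+l\sqrt d\,(e_2e_3^t-e_3e_2^t),$$
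where $M$ is symmetric and $M$ and $l$ are defined over $k$. Expanding the determinant gives
$$\det N=\det M+d\,l^2M_{11}.$$
Put $m=-dM_{11}$. The map $x\mapsto(M,l,m)$ is injective because $X$ is not a cone. Its image $V$ satisfies $X=\Sigma\cap\PP(V)$.

{\bf Step 2.} {\it Admissibility and the singular point.} Suppose that $e\in V$. The corresponding matrix $N$ kills $u$, so $e$ represents $O$. The plane section $m=\det M=0$ is then a cone with vertex $O$. This contradicts the choice of $O$, so $V$ is admissible.

On $V$ we have $\langle x,s\rangle=M_{11}+m/d=0$. Hence $s\in V^\perp$, and $s\in\Sing\Sigma$ by \eqref{sing}.

{\bf Step 3.} {\it The class of the conic.} Over $k(X)$, the quadratic form $w^*Nw$ modulo its radical has dimension $4$ and is similar to the norm form of $\cA$. Its restriction to $U$ is the nondegenerate ternary form $M$. A ternary subform of a form similar to a quaternion norm form defines the conic of that quaternion algebra.
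\end{proof}

\begin{proposition}\label{quintic}
The conic over $k(X)$ with class $\cA$ is birational over $k$ to a conic over $k(\PP^2)$ whose Brauer class is unramified outside a plane curve of degree at most $5$.
\end{proposition}

\begin{proof}
Take $V$ as in Proposition \ref{node}. By Theorem \ref{duality} (i) it suffices to consider $\cC'\to X'$. Write a vector of $V^\perp$ as $y+ts$, where $y=(M,l,m)$ ranges over a $3$-dimensional complement of $ks$. Then
$$F(y+ts)=F(y)+t\,q(y),\qquad q(y)=M_{22}M_{33}-M_{23}^2+l^2/d.$$
A cubic cone with isolated singularities is not rational, so $q\neq0$. Setting $t=-F(y)/q(y)$ identifies the open set $q\neq0$ of $\PP^2$ with an open set of $X'$. Write $y+ts=(M',l',m')$. On this open set
$$m'=m-t/d=c(y)/q(y),\qquad c(y)=m\,q(y)+F(y)/d.$$
The cubic form $c$ is nonzero, since $m'$ does not vanish identically on $X'$.

Let $D\subset\PP^2$ be a prime divisor not contained in the curve $qc=0$, and let $\pi$ be a local equation of $D$. At the generic point of $D$ the function $m'$ is a unit, so $\det M'=l'^2m'$ has even valuation. This point is a smooth point of $\Sigma$ by Proposition \ref{normal}, so $M'$ has rank at least $2$ modulo $\pi$. Hence $M'$ diagonalizes as $\langle u_1,u_2,\pi^{2j}u_3\rangle$ with units $u_i$. The class of the conic is therefore unramified at $D$.
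\end{proof}

\section{The torsors over conic bundles and the proof of the main theorem}

From now on $k$ is a number field. We use the following known results.

\begin{itemize}
\item[(a)] {\it Universal torsors} \cite[Prop.~2.1.1, Th.~2.1.2, \S3.7]{CTS}. Let $S$ be smooth, projective and geometrically rational, and let $\cT$ be a universal torsor over $S$. Every torsor under a torus over $\cT$ comes from $k$. So does the Brauer group of a smooth projective model of $\cT$. Every point of the Brauer--Manin set of $S$ lifts, at all places, to one universal torsor.

\item[(b)] {\it Descent.} Torsors over $k$ under tori have property (BM) \cite{San}. If $Z'\to Z$ is a torsor under a torus, with $Z$ smooth and geometrically rationally connected, and all twists of $Z'$ have (BM), then $Z$ has (BM) \cite[Cor.~2.2]{HW}.

\item[(c)] {\it Fibrations} \cite{Har1,Har2}. Let $Z$ be smooth and projective, and let $Z\to\PP^1$ have geometrically rational generic fibre. Assume that every fibre has a geometrically integral component of multiplicity one, and that almost all fibres over $\PP^1(k)$ have (BM). Then $Z$ has (BM).

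\item[(d)] {\it Zero-cycles.} Let $S\to\PP^1$ be a relatively minimal conic bundle with $r$ singular geometric fibres. Let $T_S$ be its N\'eron--Severi torus, and let $\theta:A_0(S)\to H^1(k,T_S)$ be the evaluation of a universal torsor. The groups $A_0(S_{k_\nu})$ vanish for almost all $\nu$. By Salberger \cite{Sal}, every element of $\bigoplus_\nu A_0(S_{k_\nu})$ orthogonal to $\Br S$ comes from $A_0(S)$, and every everywhere locally trivial class of $H^1(k,T_S)$ lies in the image of $\theta$. By Colliot-Th\'el\`ene and Coray \cite{CTC}, if $r\leqslant5$ then every zero-cycle of degree one is rationally equivalent to a rational point.

\item[(e)] {\it Rationality.} For $S$ as in (d) with $r\leqslant5$, a universal torsor with a rational point is stably $k$-rational. For $r\leqslant3$ the surface itself is rational \cite{Isk}. The case $r=4$ is \cite[Th.~1]{CTSk}. For $r=5$ the surface is birational to a quartic del Pezzo surface \cite{Isk}, and \cite[Th.~1.1]{TZ} applies.
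\end{itemize}

Blowing up a closed point of a surface adds a permutation module to the geometric Picard group. The universal torsors over the two surfaces then correspond bijectively. Corresponding torsors are stably birational and have points over the same fields. This is used in (e) and below.

\begin{lemma}\label{surface}
Let $S$ be a smooth projective surface with a rational point, birational to a conic bundle over $\PP^1$ with at most $5$ singular geometric fibres. Then every torsor $Z\to S$ under a torus has property {\rm(BM)}.
\end{lemma}

\begin{proof}
We first show that a universal torsor $\cT_S$ with points in all completions is stably rational. We may assume that $S$ is relatively minimal. Let $\theta:CH_0(S)\to H^1(k,T_S)$ be the evaluation of $\cT_S$. Choose $O\in S(k)$, and for each place choose $P_\nu\in S(k_\nu)$ with $\theta(P_\nu)=0$.

The classes $\theta(P_\nu-O)$ are the localizations of the global class $-\theta(O)$. So the family $(P_\nu-O)$ is orthogonal to $\Br S$. By the two statements of Salberger in (d), there is $z\in A_0(S)$ with $\theta(z)=-\theta(O)$. The cycle $O+z$ is rationally equivalent to a rational point $P$, and $\theta(P)=0$. Thus $\cT_S(k)\neq\emptyset$, and (e) applies.

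The twists of the torsor $Z\times_S\cT_S\to Z$ are obtained by letting $\cT_S$ run through all universal torsors. By (a), each is the product of $\cT_S$ and a torsor over $k$ under a torus. Such a product either has no point in some completion or is stably birational to its second factor. In both cases it has (BM). By (b), so does $Z$.
\end{proof}

\begin{proposition}\label{threefold}
Let $Y$ be a smooth projective threefold with $Y(k)$ Zariski dense. Assume that $Y$ is birational to a conic over $k(\PP^2)$ whose class is unramified outside a curve $\Gamma$ of degree at most $5$. Then every torsor $Z\to Y$ under a torus has property {\rm(BM)}.
\end{proposition}

\begin{proof}
Spread the conic out to a smooth conic bundle over a dense open subset of $\PP^2\setminus\Gamma$. By density, the fibre over some rational point $y_0$ has a rational point. Replace $Y$ by a blow-up, and $Z$ by its pull-back. We may then assume that the pencil of lines through $y_0$ defines a morphism $f:Y\to\PP^1$.

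The point above $y_0$ gives a smooth rational point on a model of the generic fibre of $f$. By the Lang--Nishimura lemma, $f$ has a section. Hence each fibre of $f$ has a geometrically integral component of multiplicity one. The same is then true for $Z\to\PP^1$, and for a smooth projective compactification $Z^c\to\PP^1$ of it.

A general line of the pencil meets $\Gamma$ in at most $5$ geometric points. So almost all fibres of $f$ over $\PP^1(k)$ satisfy the hypotheses of Lemma \ref{surface}, and the corresponding fibres of $Z^c$ have (BM). We conclude by (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $K=k$, then $X$ is a blow-up of $\PP^2_k$, the torus $T$ is quasi-trivial, and $\cT$ is rational. Let $K\neq k$. By Lemma \ref{chord} the value $0$ is attained on $X(k)$. So in all cases $\cA$ becomes equal on $\cT$ to $\cA(P)$ for some $P\in X(k)$.

Let $Y\to X$ be a smooth projective model of the conic over $k(X)$ with class $\cA+\cA(P)=t_P^*\cA$. The involution $t_P$ shows that $Y$ is birational over $k$ to the conic with class $\cA$. By Lemma \ref{chord} and Proposition \ref{quintic}, $Y$ satisfies the hypotheses of Proposition \ref{threefold}. Hence $\cT\times_XY$ has property (BM).

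The conic splits over $k(\cT)$, so $\cT\times_XY$ is birational to $\cT\times\PP^1$. Therefore $\cT$ has property (BM). By (a), the Brauer--Manin set of a smooth projective model of $\cT$ consists of all its adelic points. Thus $\cT$ satisfies the Hasse principle and weak approximation.
\end{proof}

\begin{proof}[Proof of Corollary \ref{closure}]
The evaluation of $\cA$ is locally constant, and it is zero at almost all places. So the condition in (i) is necessary.

Conversely, by (a) the point $(P_\nu)$ lifts to a universal torsor $\cT$, on which $\cA$ equals a constant class $a\in\Br k$. The localizations of $a$ are the classes $\cA(P_\nu)$. If they agree with those of $\cA(P)$, then $a=\cA(P)$, and Theorem \ref{main} shows that $(P_\nu)$ is a limit of rational points. The last assertion of (i) follows from Lemma \ref{chord}.

In the situation of (ii), let $\cT$ be a universal torsor with points in all completions. Its constant class $a$ has at most one nonzero local invariant. By reciprocity $a=0$, and Theorem \ref{main} applies. Property (BM) for $X$ then follows from (a).
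\end{proof}

\section{Appendix}

Theorem \ref{duality} (iii) follows from a more precise statement. It extends Hesse's symmetric determinantal representation from a plane section to the whole surface.

\begin{proposition}\label{present}
Let $X\subset\PP^3_k$ be a smooth cubic surface. Let $C=X\cap\{l=0\}$ be a geometrically integral plane section, and let $\eta\in\Pic\overline C$ be a Galois-invariant class of order $2$. Then $X$ has an equation $\det M-l^2m=0$ over $k$, where $M$ is a symmetric $3\times3$ matrix of linear forms and $m$ is a linear form.
\end{proposition}

\begin{proof}
The obstruction in $\Br k$ to representing $\eta$ by a line bundle on $C$ is killed by $2$ and by $3$, so it vanishes. Since $\eta$ has no cohomology, $\eta(1)$ is the cokernel of a $3\times3$ matrix $M_0$ of linear forms on the plane \cite{B}.

We have $\mathcal Ext^1(\eta(1),\cO(-1))\cong\eta(1)$. The argument of Lemma \ref{herm}, with transposition in place of $*$, shows that $M_0$ can be taken symmetric or skew-symmetric. It is symmetric because $\det M_0\neq0$.

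Up to a constant, the entries of $\adj M_0$ restrict on $C$ to the products $s_is_j$ of a basis of $H^0(\eta(1))$. The image of $C$ under $|\eta(1)|$ is a cubic and lies on no conic. So these six entries are linearly independent, and they span the ternary quadratic forms.

Scale the equation of $X$ so that it equals $\det M_0+lQ$ modulo $l^2$, where $Q$ is a quadratic form in the three coordinates of the plane. There is a constant symmetric matrix $S$ with $\Tr(\adj M_0\cdot S)=Q$. For $M=M_0+lS$, the difference between $\det M$ and the equation of $X$ is divisible by $l^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{duality} (iii)]
The tangent plane section $C$ at a general rational point is an irreducible nodal cubic. The group $\Pic^0\overline C\cong\bar k^\times$ has a unique element of order $2$, which is therefore Galois-invariant. Proposition \ref{present} gives a linear map $(M,l,m):k^4\to E$. It is injective because $X$ is not a cone. Let $V$ be its image.

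Suppose that $e\in V$. Then $X$ has the equation $\det M(y)=l^2m(y)$, where $y$ denotes the coordinates on the plane of $C$. The node of $C$ is then a singular point of $X$, which is impossible. So $V$ is admissible.
\end{proof}

\end{document}
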